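\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lesssim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\state}[2]{\par\medskip\noindent\textbf{#1.} {\itshape #2}\par\medskip}

\title{Endpoint bounds for spherical maximal operators with arbitrary sets of radii}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $d\ge2$, let $\cA_tf(x)$ be the mean of $f$ over the sphere $S(x,t)\subset\R^d$ with center $x$ and radius $t$, and for $E\subset(0,\infty)$ put
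$$\cM_Ef(x)=\sup_{t\in E}|\cA_tf(x)|.$$
By theorems of Stein \cite{St} and Bourgain \cite{B1}, this operator is bounded on $L^p$ for every $E$ when $p>p_d:=d/(d-1)$. Seeger, Wainger and Wright \cite{SWW1} found the critical exponent of each individual set $E$. This paper concerns what happens at that exponent.

Let $N(E,\delta)$ be the least number of intervals of length $\delta$ that cover $E$, with $N(\emptyset,\delta)=1$. Set $E^k=E\cap[2^k,2^{k+1})$ and $n_{k,j}=N(E^k,2^{k-j})$. For $1<p<p_d$ and $\beta=(d-1)(p-1)$ consider the conditions
\begin{gather}
\sup_{l\in\mathbb Z}\sum_{j\ge0}2^{-j\beta}n_{l+j,j}<\infty,\tag{1.1}\\
\sup_{k\in\mathbb Z,\,j\ge0}2^{-j\beta}n_{k,j}<\infty.\tag{1.2}
\end{gather}
Their counterparts for $p=p_d$, in which $I$ ranges over intervals, are
\begin{gather}
\sup_{|I|\ge1}\frac1{|I|}\sum_{k\in I}\sum_{1\le j\le|I|}j^{1/(d-1)}2^{-j}n_{k,j}<\infty,\tag{1.3}\\
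\sup_{k\in\mathbb Z,\,j\ge1}j^{1/(d-1)}2^{-j}n_{k,j}<\infty.\tag{1.4}
\end{gather}
On radial functions, (1.1) characterizes $L^p$ boundedness and (1.2) characterizes weak type $(p,p)$; for $d\ge3$, (1.3) and (1.4) do the same at $p_d$ \cite{SWW2}. In particular these conditions are necessary.

Seeger, Tao and Wright \cite{STW} proved that (1.1), (1.2) and (1.3) suffice for general functions under a regularity hypothesis: roughly, each $E^k$ must be a union of equally spaced sets whose endpoints form a thinner set. In place of (1.4) they needed an additional double logarithm. Their hypothesis admits convex sequences and excludes Cantor sets, and they asked whether it is needed. Roos and Seeger \cite[Problems 3.2--3.4]{RS} conjectured that it is not, and posed the middle third Cantor set as a model problem; see also \cite{FLLRS}. We show that the conjectured bounds hold in high dimensions and fail in the plane. Here is a special case.

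\state{Theorem 1.1}{(i) There is an absolute constant $c_0>0$ with the following property. Let $E\subset[1,2]$ satisfy $N(E,\delta)\lc\delta^{-\beta}$, where $0<\beta<\min\{1,c_0(d-1)\}$, and let $p=1+\beta/(d-1)$. Then $\cM_E$ is bounded on $L^p(\R^d)$, and the maximal operator of $\bigcup_k2^kE$ is of weak type $(p,p)$.

(ii) Let $d=2$ and let $E=\{1+\sum_{i\ge1}b_i4^{-i}:b_i\in\{0,2\}\}$, so that $N(E,\delta)\approx\delta^{-1/2}$. Then $\cM_E$ is not of weak type $(3/2,3/2)$.}

Our main results follow. In the first three, $p_0>1$ is one absolute constant, independent of the dimension, and $E\subset(0,\infty)$ is arbitrary.

\state{Theorem I}{Let $d\ge2$ and $1<p<\min\{p_0,p_d\}$. Then $\cM_E$ is bounded on $L^p(\R^d)$ if and only if (1.1) holds.}

\state{Theorem II}{Let $d\ge2$ and $1<p<\min\{p_0,p_d\}$. Then $\cM_E$ is of weak type $(p,p)$ if and only if (1.2) holds.}

\state{Theorem III}{Suppose that $p_d<p_0$. Then $\cM_E$ is bounded on $L^{p_d}(\R^d)$ if and only if (1.3) holds, and it is of weak type $(p_d,p_d)$ if and only if (1.4) holds.}

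\state{Theorem IV}{Let $d=2$ and $4/3<p\le2$. There is a set $E\subset[1,2]$ satisfying (1.1) and (1.2) if $p<2$, and (1.3) and (1.4) if $p=2$, for which $\cM_E$ is not of weak type $(p,p)$.}

\noindent\emph{Remarks.}
(a) For all $d$ beyond an absolute constant, Theorems I--III characterize strong and weak type $(p,p)$ for every $p>1$ and every $E$. They include the middle third Cantor set in those dimensions.

(b) Under the regularity hypothesis of \cite{STW} we also remove the double logarithm in every dimension $d\ge3$; see \S7.2.

(c) The proof gives a very small value of $p_0-1$, which we have not computed. Without regularity, the ranges $p_0\le p\le p_d$ for $d\ge3$ and $p_0\le p\le4/3$ for $d=2$ remain open.

\medskip
The positive results come from a power law for unions of spheres. Let $\mathcal Z=\{(y,t)\in\R^{d+1}:|y|\le1/100,\ 1\le t\le3\}$.

\medskip\noindent\textbf{Definition.} A \emph{tree} $\cT$ of height $N$ consists of finite families $\cQ_1,\dots,\cQ_N$ (its generations) of disjoint dyadic cubes in $\mathcal Z$, such that each cube of $\cQ_{n+1}$ is a proper subcube (a child) of a cube of $\cQ_n$. Let $\ell(Q)$ be the sidelength of $Q$. Project the union of the children of $Q$ to each of the $d+1$ coordinate axes, and let $\rho(Q)$ be the sum of the measures of these projections. Thus $\rho=0$ on $\cQ_N$. Put
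$$\fm(\cT)=\frac1N\sum_{Q\in\cT}\ell(Q)+\sum_{Q\in\cT}\rho(Q).$$

\state{Proposition 1.2}{There is an absolute constant $c\in(0,1)$ such that every tree of height $N$ satisfies
$$\Big|\bigcup_{Q\in\cQ_N}\bigcup_{(y,t)\in Q}S(y,t)\Big|\le C_dN^{-c}\,\fm(\cT).$$}

This is a quantitative version of the Besicovitch projection theorem. Power laws for Favard length go back to Nazarov, Peres and Volberg \cite{NPV}. For particular self-similar sets see also \cite{BLV,JMMR,FC}, and for a curved version \cite{CDT}. For general sets, much slower rates were obtained by Tao \cite{T}, by Davey and Taylor \cite{DT} in a nonlinear setting, and by D\k abrowski \cite{D2} for Ahlfors regular sets.

Two ideas in our proof are borrowed. Enlarging a set of good directions by passing to the parents of maximal dyadic intervals is due to D\k abrowski \cite{D1,D2}, and Lemma 3.7 is a form of the quantitative two projection theorem of \cite{T}. We apply the enlargement only once, to an almost extremal tree, and this is what produces a power of $N$. The counterexample starts from the tiling used in \cite[\S8.2]{STW} for a related operator.

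\medskip
\emph{Structure of the paper.} \S2 records the results we use from \cite{STW}. Proposition 1.2 is proved in \S3. In \S4 we use it to count the scales at which a sphere meets a family of cubes, and in \S5 we deduce bounds for radii in one dyadic interval. The $L^p$ estimates are in \S6, the weak type estimates in \S7, and the counterexamples in \S8.

\section{Estimates on spherical means and atomic decompositions}

Let $\cA_t=\sum_{j\ge0}\cA_t^j$ be the smooth decomposition of \cite[(2.1)]{STW}, in which $\cA_t^j$ is localized to frequencies $|\xi|\approx2^j/t$. Let $[f]_m$ be the function equal to $(|Q|^{-1}\int_Q|f|^2)^{1/2}$ on each dyadic cube $Q$ of sidelength $2^m$. Then $\|f\|_s\le\|[f]_m\|_s$ for $1\le s\le2$.

\state{Lemma 2.1 \cite[Lemmas 2.1, 2.2]{STW}}{Let $E\subset[1,2]$, $t\in[1,2]$ and $j\ge10$.

(i) The kernel of $\cA^j_t$ is $O(2^j(1+2^j||x|-t|)^{-d-1})$.

(ii) For $s=1,2$, $\|\sup_{t\in E}|\cA_t^jf|\|_s^s\lc N(E,2^{-j})2^{-j(d-1)(s-1)}\|f\|_s^s$.

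(iii) For $0\le\sigma\le j$, $\|\sup_{t\in E}|\cA_t^jf|\|_1\lc2^{-\sigma(d-1)/2}N(E,2^{-j})\|[f]_{\sigma-j}\|_1$.}

For $\sigma\ge1$ and a finite family $g=(g_l)_{l\in\mathbb Z}$ of compactly supported $L^2$ functions, put $\phi_l=[g_l]_{\sigma-l}$ and
$$\fM_{\sigma,k}g=\sup_{t\in E^k}\Big|\sum_{j\ge\max\{\sigma,10\}}\cA_t^jg_{j-k}\Big|,\qquad \fM_\sigma g=\sup_k\fM_{\sigma,k}g.$$
The atomic decomposition of $L^p$ gives the following reduction.

\state{Proposition 2.2 \cite[Proposition 3.3]{STW}}{Let $1<p<2$ and $q\in\{p,\infty\}$, and assume (1.2), which is automatic for $p=p_d$. If for some $\gamma>0$ and all $\sigma,g$
\begin{equation}\|\fM_\sigma g\|_{L^{p,q}}^p\lc2^{-\gamma\sigma}\sum_l\|\phi_l\|_p^p,\tag{2.1}\end{equation}
then $\cM_E$ maps $L^p$ to $L^{p,q}$.}

\section{Unions of spheres}

In this section $C,C_0,C_1$ are absolute constants, while $\lc$ may depend on $d$. We write $B(s,r)=(s-r,s+r)$.

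\subsection*{3.1. Reduction to a recursive inequality}
Write $y=(y',y_d)$ in an arbitrary orthonormal frame. For $z=(y,t)\in\mathcal Z$ and $\theta\in\Omega=\{\theta\in\R^{d-1}:|\theta|\le1/4\}$ let
$$\pi_\theta z=y_d+\sqrt{t^2-|\theta-y'|^2}.$$
The graph of $\theta\mapsto\pi_\theta z$ is a cap of $S(y,t)$, and the caps from finitely many fixed frames cover the sphere. For a line segment $J\subset\Omega$ let $d_J(z,z')=\max_{\theta\in J}|\pi_\theta z-\pi_\theta z'|$. We denote diameters with respect to $d_J$ by $\diam_J$.

\state{Lemma 3.1}{Let $h(\theta)=\pi_\theta z-\pi_\theta z'$. With derivatives taken along $J$,
$$|J|\max_J|h'|+|J|^2\max_J|h''|\le C_0d_J(z,z').$$
If $J\subset\hat J\subset\Omega$ and $|\hat J|\le2|J|$, then $d_{\hat J}\le C_0d_J$.}

\begin{proof}
Over a line, each graph is a circular arc $\varphi$, with $\varphi',\varphi''$ absolutely bounded and $\varphi'''=3\varphi'\varphi''^2/(1+\varphi'^2)$. Hence $|h'''|\le C(|h'|+|h''|)$. On a segment of length $\tau$ we have $\tau\|h'\|_\infty+\tau^2\|h''\|_\infty\le C(\|h\|_\infty+\tau^3\|h'''\|_\infty)$. For small $\tau$ the last term can be absorbed, and longer segments can be subdivided. The bound for $h'$ shows that lengthening $J$ by a small absolute proportion at most doubles $d_J$. This gives the second assertion.
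\end{proof}

Let $r(Q)=C_d\ell(Q)$, with $C_d$ so large that $|h|+|\nabla h|\le r(Q)$ on $\Omega$ whenever $z,z'\in Q$. Let $I_Q(\theta)$ be the open $r(Q)$-neighborhood of $\pi_\theta Q$. It is an interval of length at most $3r(Q)$, and it increases with $Q$. For a tree of height $N$ put
$$b_\cT(\theta)=\Big|\bigcup_{Q\in\cQ_N}I_Q(\theta)\Big|.$$
Let $F(N)$ be the supremum of $\|b_\cT\|_q/\fm(\cT)$ over these trees, where $\Omega$ carries normalized Lebesgue measure. Since $b_\cT\le3\sum_{Q\in\cQ_n}r(Q)$ for each $n$, we have $F(N)\lc1$.

\state{Proposition 3.2}{There are absolute constants $q,M\ge2$ and $\eps>0$ such that for $N\ge N_0(d)$
$$F((2M+1)N)\le\max\{(1-\eps)F(N),\,N^{-1/20}\}.$$}

Iteration gives $F(N)\lc N^{-c}$, with an absolute $c>0$, when $N$ is a power of $2M+1$. Truncating any tree at the largest such height multiplies $\fm$ by at most $2M+1$ and does not decrease $b_\cT$. Thus Proposition 1.2 follows.

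The rest of the section proves Proposition 3.2. We choose absolute constants in the order
$$\eta_1,\quad\eta_2,\quad q,\quad\eta_3,\quad a,\quad n,\quad M=n^2+8,\quad\eps_1,\quad\eps.$$
Here $q$ and $n$ are large, and $\eta_1,\eta_2,\eta_3,a,\eps_1,\eps$ are small, each in terms of its predecessors. Finally $N$ is large in terms of all of these and $d$. We put $A=2^N$.

\subsection*{3.2. An almost extremal tree}
Suppose that $\cT$ has height $(2M+1)N$ and that $b=b_\cT$ satisfies
\begin{equation}\|b\|_q>\max\{(1-\eps)F(N),\,N^{-1/20}\}\,\fm(\cT).\tag{3.1}\end{equation}
We shall derive a contradiction.

Divide the generations into $2M+1$ blocks of $N$ consecutive ones. For $0\le i\le M$ let $\cR_i=\cQ_{2iN+1}$. For $R\in\cR_i$ let $V_R(\theta)$ be the union of the $I_Q(\theta)$ with $Q\in\cQ_{(2i+1)N}$ and $Q\subset R$. Let $Z$ consist of one point from each cube of $\cR_M$. For $z\in Z$ let $R_i(z)$ be the cube of $\cR_i$ containing $z$, and put $r_i(z)=r(R_i(z))$. Then for $i<M$
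\begin{equation}r_{i+1}(z)\le r_i(z)/A,\qquad B(\pi_\theta z,2Ar_{i+1}(z))\subset V_{R_i(z)}(\theta).\tag{3.2}\end{equation}

The set $U(\theta)=\bigcup_{R\in\cR_M}V_R(\theta)$ has measure $b(\theta)$. Using a fixed ordering of $Z$, partition it into sets $U_z(\theta)\subset V_{R_M(z)}(\theta)$, $z\in Z$. For cubes $P$ in generations up to $\cR_M$ put $U_P=\bigcup_{z\in P}U_z$. Then
$$U_z\subset B(\pi_\theta z,2r_M(z)),\qquad U_P\subset I_P,\qquad U_R\subset V_R.$$

Each block splits into trees of height $N$, one for each cube of its first generation. In each block the functions $b_{\cT'}$ of these trees add up to at least $b$. Over all blocks, the numbers $\fm(\cT')$ add up to at most $(2M+1)\fm(\cT)$. Hence (3.1) forces near equality in every block, and in particular
\begin{equation}\sum_{R\in\cR_i}\big\||V_R|\big\|_q\le(1+CM\eps)\|b\|_q,\qquad0\le i\le M.\tag{3.3}\end{equation}
Let $\nu_0$ be the probability measure on $Z$ with $\nu_0(z)$ proportional to $\||U_z|\|_q$, and define
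$$e(\theta)=\sum_{i=0}^M\sum_{R\in\cR_i}|V_R(\theta)\setminus U_R(\theta)|+\sum_{z\in Z}\big||U_z(\theta)|-\nu_0(z)b(\theta)\big|.$$

We claim that $\|e\|_q\le\eps_1^2\|b\|_q$ if $\eps$ is small. For $e_i=\sum_{R\in\cR_i}|V_R\setminus U_R|$ use (3.3) and $\|b\|_q^q+\|e_i\|_q^q\le\|b+e_i\|_q^q$. For the second sum, let $\Phi$ be the norming functional of $b$, and let $u_z$ be the function $|U_z|$ normalized in $L^q$. By (3.3) with $i=M$, $\sum\nu_0(z)(1-\Phi u_z)\le CM\eps$. By uniform convexity of $L^q$, the sum $\sum\nu_0(z)\|u_z-b/\|b\|_q\|_q$ therefore tends to zero with $\eps$, uniformly in $\cT$ and $d$. The claim follows.

For $\lambda>0$ consider the subsets of $\Omega$
$$G=\{\lambda<b\le2\lambda,\ e\le\eps_1\lambda\},\qquad G'=\{b>(1-\eta_3)\lambda\}\cup\{e>\eps_1\lambda\}.$$
In normalized measure,
\begin{align*}
\int_0^\infty|G'\setminus G|\,q\lambda^{q-1}d\lambda&\le\big((1-\eta_3)^{-q}-1+2^{-q}+\eps_1^q\big)\|b\|_q^q,\\
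\int_{\|b\|_q/2}^\infty|G|\,q\lambda^{q-1}d\lambda&\ge(1-2^{1-q}-\eps_1^q)\|b\|_q^q.
\end{align*}
We can therefore fix $\lambda\ge\|b\|_q/2$ such that
\begin{equation}|G'\setminus G|<\eta_2^2|G|,\qquad\fm(\cT)\le2N^{1/20}\lambda.\tag{3.4}\end{equation}
Let $\nu=\lambda\nu_0$, and let $\nu_\theta$ be its image under $\pi_\theta$. For $\theta\in G$ and $Y\subset Z$,
\begin{equation}\nu(Y)\le\sum_{z\in Y}|U_z(\theta)|+\eps_1\lambda,\qquad\sum_{R\in\cR_i}|V_R(\theta)|\le3\lambda.\tag{3.5}\end{equation}

\subsection*{3.3. Good pairs}
We call $(\theta,z)\in\Omega\times Z$ \emph{$0$-good} if $\theta\in G$ and the following hold.
\begin{itemize}
\item[(a)] If $i<M$, $w\in Z$, $r_{i+1}(w)\ge r_{i+1}(z)$ and $|\pi_\theta w-\pi_\theta z|\le Ar_{i+1}(w)$, then $R_i(w)=R_i(z)$.
\item[(b)] If $I$ is an interval with $|I|\ge r_{M-1}(z)$ and $\dist(\pi_\theta z,I)\le100|I|$, then $\nu_\theta(I)\le2|I|$. If moreover $|I|\le r_1(z)$, then $\nu_\theta(I)\ge|I|/4$.
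\end{itemize}
Property (a) and (3.2) imply, for every $w\in Z$,
\begin{equation}r_{i+1}(w)\le A^{-1}\max\{r_i(z),|\pi_\theta w-\pi_\theta z|\}.\tag{3.6}\end{equation}
If both $(\theta,z)$ and $(\theta,w)$ are $0$-good, then (a), applied to the point with the smaller $r_{i+1}$, gives
\begin{equation}|\pi_\theta w-\pi_\theta z|\le Ar_{i+1}(z)\ \Longrightarrow\ R_i(w)=R_i(z).\tag{3.7}\end{equation}

\state{Lemma 3.3}{For $\theta\in G$, the set of $z$ for which $(\theta,z)$ is not $0$-good has $\nu$-measure at most $C\eps_1\lambda$.}

\begin{proof}
If (a) fails, then $U_z\subset V_R\setminus U_R$ for $R=R_i(w)$, by (3.2). These $U_z$ have total measure at most $e(\theta)$.

Let $V=\bigcup_{R\in\cR_0}V_R$. The measure
$$\mu=\sum_w\big||U_w|-\nu_0(w)b\big|\,\delta_{\pi_\theta w}+\chi_{V\setminus U}\,ds$$
has mass at most $e(\theta)$. So the union of the intervals $I^*$ with $\mu(I^*)>10^{-4}|I^*|$ has measure at most $Ce(\theta)$. By (3.5) it suffices to verify (b) when $z$ satisfies (a) and $U_z$ is not contained in this union.

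For $I$ as in (b), the interval $205I$ contains $U_z$, so $\mu(I)\le|I|/10$. If $\pi_\theta w\in I$ or $U_w$ meets $I$, then (3.6) gives $r_M(w)\le C|I|/A$. Hence
$$\big|(b/\lambda)\nu_\theta(I)-|U\cap I|\big|\le|I|/10+C|I|/A.$$
If $|I|\le r_1(z)$, then $I\subset V$ by (3.2), so $|I\setminus U|\le|I|/10$. Since $1<b/\lambda\le2$, (b) follows.
\end{proof}

Call a segment $J\subset\Omega$ \emph{full} if $|J\setminus G|\le\eta_2|J|$. Fix a full segment $J$. A pair $(\theta,z)\in J\times Z$ is \emph{$(k+1)$-good} (for $J$) if it is $k$-good and
\begin{itemize}
\item in each subsegment of $J$ containing $\theta$, the $\theta'$ for which $(\theta',z)$ is not $k$-good form a proportion at most $\eta_1$;
\item for each interval $I\ni\pi_\theta z$, the $w\in\pi_\theta^{-1}I$ for which $(\theta,w)$ is not $k$-good have $\nu$-measure at most $\eta_1\nu_\theta(I)$.
\end{itemize}
The uncentered maximal operator on the line has weak $(1,1)$ norm at most $2$ for every measure. Thus
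\begin{equation}(d\theta\times\nu)\{\text{pairs not $5$-good}\}\le(1+4/\eta_1)^5(\eta_2+C\eps_1)|J|\lambda\le|J|\lambda/100.\tag{3.8}\end{equation}

\subsection*{3.4. A Lipschitz estimate}
We regard the points of $Z$ as curves over $J$. Two curves \emph{meet} on a subsegment if they take the same value at some point of it. The first step is that few curves meet a good one.

\state{Lemma 3.4}{Let $(\theta_1,w)$ be $2$-good, $\theta_1\in J'\subset J$ and $D>0$. The set of $u\in Z$ that meet $w$ on $J'$ and satisfy $d_{J'}(u,w)\le D$ has $\nu$-measure at most
$$C\big(\eta_1D+|J'|r_{M-2}(w)+r_{M-1}(w)\big).$$}

\begin{proof}
Put $r=r_{M-1}(w)$. If $D\le r$, apply (b) at $\theta_1$. So assume $D>r$. The curves $u\in R_{M-2}(w)$ that meet $w$ satisfy $|\pi_{\theta_1}u-\pi_{\theta_1}w|\le|J'|r_{M-2}(w)$, and (b) handles them too.

For the remaining curves $u$, the difference $\pi_\theta u-\pi_\theta w$ has slope at most $v=C_0D/|J'|$ on $J'$. Divide $J'$ into pieces of equal length $\tau$, with $r/2\le v\tau\le r$. Call a piece good if it contains a point $\theta$ with $(\theta,w)$ $1$-good.

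If $u$ meets $w$ on a good piece, then $|\pi_\theta u-\pi_\theta w|\le r$ at that point. By (3.7), $(\theta,u)$ is not $0$-good. These curves have measure at most $4\eta_1r\le8\eta_1v\tau$ for each piece.

A maximal run of $m$ bad pieces is adjacent to a good piece, since the piece containing $\theta_1$ is good. By (b) at the good point of that adjacent piece, the curves meeting $w$ on the run have measure at most $4(m+1)v\tau$. The bad pieces have total length at most $\eta_1|J'|$. Summing over good pieces and runs gives $C\eta_1v|J'|$.
\end{proof}

Fix $\theta_0\in J$. For an interval $I$, let $Z(I)$ be the set of $z$ with $\pi_{\theta_0}z\in I$ and $(\theta_0,z)$ $4$-good. If $(\theta_0,z_0)$ is $5$-good, then (b) gives
\begin{equation}\nu(Z(I))\ge|I|/5\quad\text{if }r_{M-1}(z_0)\le|I|\le r_1(z_0)\text{ and }\dist(\pi_{\theta_0}z_0,I)\le100|I|.\tag{3.9}\end{equation}
Let $C_1=1000C_0$. The next lemma improves a large bound on the spread of a bundle of curves to a smaller one.

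\state{Lemma 3.5}{Let $(\theta_0,z_0)$ be $5$-good and $\theta_0\in J'\subset J$. Let $I$ be an interval of length $\delta$ with $\dist(\pi_{\theta_0}z_0,I)\le20\delta$ and
$$\max\{r_{M-3}(z_0),\,|J'|r_{M-4}(z_0)\}\le\delta\le r_2(z_0).$$
If $\diam_{J'}Z(3I)\le C_1\delta$, then $\diam_{J'}Z(I)\le100\delta$.}

\begin{proof}
Suppose that $z,z'\in Z(I)$ and $d_{J'}(z,z')>100\delta$. By Lemma 3.1 we may label them so that $\pi_\theta z'-\pi_\theta z>50\delta$ on a subsegment of length $|J'|/(2C_0)$. Choose $\theta_1$ in this subsegment with $(\theta_1,z)$ $3$-good.

By (3.7) we have $r_1(z)=r_1(z_0)\ge A\delta$. By (3.6), both $|J'|r_{M-3}$ and $r_{M-2}$ are at most $C\delta/A$ at $z$ and at $z'$. Hence (b) applies to $I_1=(\pi_{\theta_1}z,\pi_{\theta_1}z+50\delta)$. The $w$ with $\pi_{\theta_1}w\in I_1$ and $(\theta_1,w)$ $2$-good have measure at least $12\delta$, whereas $\nu_{\theta_0}(3I)\le6\delta$. So one such $w$ satisfies $\pi_{\theta_0}w\notin3I$. Another use of (3.6), now at $\theta_1$, shows that
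\begin{equation}|J'|r_{M-2}(u)+r_{M-1}(u)\le C\delta/A\qquad\text{for }u=z,z',w.\tag{3.10}\end{equation}

Let $I_-$ and $I_+$ be the lower and upper thirds of $3I$. Apply Lemma 3.4 to $z$ and to $z'$, with $D=C_1\delta$. By (3.9) and (3.10) there are sets $Z_\pm\subset Z(I_\pm)$, each of measure at least $\delta/6$, such that $Z_-$ stays below $z$ and $Z_+$ stays above $z'$ throughout $J'$. At $\theta_1$, therefore, $w$ lies between $Z_-$ and $Z_+$.

Move from $\theta_1$ towards $\theta_0$. Stop when $|\pi_\theta w-\pi_\theta z|$ first equals $2C_1\delta$, or at $\theta_0$ if this never happens. At the stopping point $w$ lies above all of $Z(3I)$ or below all of it. On the segment traversed, $w$ thus meets every curve of $Z_+$ or every curve of $Z_-$, and it stays within $3C_1\delta$ of them. Lemma 3.4 and (3.10) give $\delta/6\le C(\eta_1C_1+A^{-1})\delta$. This is false for small $\eta_1$ and large $N$.
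\end{proof}

\state{Lemma 3.6}{If $(\theta_0,z_-)$ and $(\theta_0,z_+)$ are $5$-good for $J$ and $R_2(z_-)=R_2(z_+)$, then
$$d_J(z_-,z_+)\le C\big(|\pi_{\theta_0}z_+-\pi_{\theta_0}z_-|+r_{M-5}(z_-)+r_{M-5}(z_+)\big).$$}

\begin{proof}
Let $s_\pm=\pi_{\theta_0}z_\pm$, with $s_-\le s_+$. By (3.7) we may assume $s_+-s_->100\max_\pm r_{M-4}(z_\pm)$, since otherwise $R_{M-5}(z_-)=R_{M-5}(z_+)$. Note that $s_+-s_-\le r_2(z_\pm)$.

For $s_-<s<s_+$ let $I(s)$ be the interval centered at $s$ with length $\delta(s)=\frac1{10}\min_\pm|s-s_\pm|$. Let $z_s$ be that one of $z_\pm$ which attains the minimum. We claim that, for $\theta_0\in J'\subset J$,
\begin{equation}\diam_{J'}Z(I(s))\le100\delta(s)\qquad\text{whenever }\delta(s)\ge|J'|r_{M-4}(z_s).\tag{3.11}\end{equation}

If $\delta(s)\le r_{M-3}(z_s)$, then $Z(I(s))\subset R_{M-4}(z_s)$ by (3.7), and the diameter is at most $2\delta(s)$. For the other $s$, the numbers $\delta(s)$ are bounded below, so (3.11) holds for all sufficiently short $J'$. It remains to pass to $J'$ from a segment $J''\ni\theta_0$ of half its length contained in it.

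Write $\delta=\delta(s)>r_{M-3}(z_s)$. The seven intervals $I(s')$ with $s'=s+k\delta/2$, $|k|\le3$, cover $3I(s)$, and their lengths lie between $0.85\delta$ and $1.15\delta$. Each satisfies the condition in (3.11) for $J''$. This is clear if $z_{s'}=z_s$, and otherwise $\delta(s')\ge(s_+-s_-)/30$. Consecutive intervals overlap in length at least $\delta/3$, so by (3.9) the sets $Z(I(s'))$ of consecutive intervals intersect. Thus $\diam_{J''}Z(3I(s))\le1000\delta$. Lemma 3.1 gives $\diam_{J'}Z(3I(s))\le C_1\delta$, and Lemma 3.5 completes the proof of (3.11).

Now take $J'=J$. Pass from $s_-+10r_{M-4}(z_-)$ to $s_+-10r_{M-4}(z_+)$ in steps of $\delta(s)/2$, the last step possibly shorter. The corresponding intervals $I(s)$ satisfy the condition in (3.11), their lengths add up to at most $C(s_+-s_-)$, and consecutive sets $Z(I(s))$ intersect. By (3.7) the first of these sets lies in $R_{M-5}(z_-)$ and the last in $R_{M-5}(z_+)$. The triangle inequality finishes the proof.
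\end{proof}

\subsection*{3.5. Differentiation}
We use two facts. The first is Bourgain's variation inequality \cite[Lemma 3.11]{B2}: the $3$-variation in $h>0$ of $h^{-1}\int_s^{s+h}\psi$ has $L^2(ds)$ norm at most $C\|\psi\|_2$.

The second is elementary. If $H$ and $\delta>0$ are functions on a measurable set $T\subset\R$, and $\kappa|s-s'|\le|H(s)-H(s')|+\delta(s)+\delta(s')$ on $T$, then
\begin{equation}\kappa|T|\le\Big|\bigcup_{s\in T}B(H(s),\delta(s))\Big|.\tag{3.12}\end{equation}
Indeed, the preimage under $H$ of a component $I$ of this union has diameter at most $|I|/\kappa$.

Fix $\theta_0\in G$; the sets $U_z$ and $U_P$ are now taken at $\theta_0$. Regard functions of $z$ as functions of $s\in U_z$, so that $|s-\pi_{\theta_0}z(s)|\le2r_M(s)$. Let $\cP_0,\dots,\cP_m$ be generations of $\cT$, in increasing order, lying between $\cR_3$ and $\cR_M$. Put $\delta_i(s)=r(P)$ for $s\in U_P$, $P\in\cP_i$. The next lemma says that a Lipschitz function with small images has small slope.

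\state{Lemma 3.7}{Let $S$ be a union of sets $U_z$, let $0<\kappa\le1\le\Lambda$, and let $g$ be a real function of $z$ such that
$$|g(s)-g(s')|\le\Lambda(|s-s'|+\delta_m(s)+\delta_m(s'))\qquad(s,s'\in S\cap U_R,\ R\in\cR_2).$$
Then there are sets $S_i\subset S$, $0\le i<m$, such that for $s,s'\in S_i\cap U_P$, $P\in\cP_i$,
\begin{equation}|g(s)-g(s')|\le2\kappa|s-s'|+4\Lambda(\delta_{i+1}(s)+\delta_{i+1}(s')),\tag{3.13}\end{equation}
and
\begin{equation}\sum_i|S\setminus S_i|\le C\Big(\frac\Lambda\kappa\Big)^2m^{1/3}\lambda+\frac1\kappa\sum_i\sum_{P\in\cP_i}\Big|\bigcup_{s\in S\cap U_P}B(g(s),4\Lambda\delta_{i+1}(s))\Big|.\tag{3.14}\end{equation}}

\begin{proof}
Work with one $R\in\cR_2$ at a time. The function
$$\tilde g(u)=\inf_{s\in S\cap U_R}\big(g(s)+\Lambda\delta_m(s)+\Lambda|u-s|\big)$$
is $\Lambda$-Lipschitz, and $|\tilde g-g|\le\Lambda\delta_m$ on $S\cap U_R$. Consider $|\tilde g(s+h)-\tilde g(s)|/h$ for $3\delta_{i+1}(s)\le h\le3\delta_i(s)$. Put $s$ in $S_i$ if this quotient is always at most $2\kappa$. Otherwise put $s$ in $S_i'$ if it is always at least $\kappa$, and in $S_i''$ if not.

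Since $\diam U_P\le3r(P)$, we get (3.13) by separating the cases $0\le s'-s<3\delta_{i+1}(s)$ and $s'-s\ge3\delta_{i+1}(s)$. In the same way, on $S_i'\cap U_P$,
$$\kappa|s-s'|\le|g(s)-g(s')|+4\Lambda(\delta_{i+1}(s)+\delta_{i+1}(s')).$$
By (3.12) the sets $S_i'$ contribute at most the last term of (3.14).

By (3.2), the difference quotients in question are averages of $\psi=\tilde g'\chi_{V_R}$. If $s$ belongs to $k$ of the sets $S_i''$, their $3$-variation $W(s)$ is at least $\kappa k^{1/3}$. Hence $k\le m^{1/3}(W(s)/\kappa)^2$. Integrate, sum over $R$, and use $\sum_R\|\psi\|_2^2\le3\Lambda^2\lambda$, which follows from (3.5).
\end{proof}

\state{Lemma 3.8}{If $J$ is full, $|J|\le N^{-1/10}$, and $J\subset\hat J\subset\Omega$ with $|\hat J|=2|J|$, then $\hat J\subset G'$.}

\begin{proof}
Let $\theta^*\in\hat J$ and $e(\theta^*)\le\eps_1\lambda$. We must show that $b(\theta^*)>(1-\eta_3)\lambda$. By (3.8) there is $\theta_0\in J\cap G$ such that $Z'=\{z:(\theta_0,z)\text{ is $5$-good}\}$ has measure at least $\lambda/2$.

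The sets $Y_i=\{z\in Z:R_i(z)\cap Z'\ne\emptyset\}$ decrease and contain $Z'$. Since $M=n^2+8$, there is $i_0$ with $3\le i_0\le M-5-n$ and $\nu(Y_{i_0}\setminus Y_{i_0+n})\le\lambda/n$. Apply Lemma 3.7 with
$$m=n,\quad\cP_i=\cR_{i_0+i},\quad\kappa=a,\quad S=\bigcup_{z\in Y_{i_0+n}}U_z,\quad g=\pi_{\theta^*}z-\pi_{\theta_0}z.$$
By Lemmas 3.1 and 3.6 its hypothesis holds with an absolute $\Lambda$, because each $z\in Y_{i_0+n}$ shares its cube of $\cP_n$ with a point of $Z'$.

The block beginning with $\cP_i$ contains a generation with $\sum r(Q)\lc\fm(\cT)$. On a cube $Q$ of that generation, $g$ oscillates by at most $2|J|r(Q)$, and $\delta_{i+1}\le r(Q)/A$. By (3.4) the last term of (3.14) is therefore $\lc(|J|+A^{-1})\fm(\cT)\lc N^{-1/20}\lambda$. For $n$ and $N$ large we obtain an $i$ with $|S\setminus S_i|\le a\lambda$.

Let $H(s)=\pi_{\theta^*}z(s)$, so that $|H(s)-s-g(s)|\le2r_M(s)$. By (3.13), on $S_i\cap U_R$ with $R\in\cP_i$,
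$$(1-2a)|s-s'|\le|H(s)-H(s')|+C(\delta_{i+1}(s)+\delta_{i+1}(s')).$$
Now (3.12) and (3.2) give $(1-2a)|S_i\cap U_R|\le|V_R(\theta^*)|$. Sum over the cubes $R$ that meet $Z'$, and use (3.5) and the definition of $e$:
$$(1-2a)\big(\nu(Y_{i_0})-(n^{-1}+\eps_1+a)\lambda\big)\le\nu(Y_{i_0})\frac{b(\theta^*)}\lambda+\eps_1\lambda.$$
Since $\nu(Y_{i_0})\ge\lambda/2$, we get $b(\theta^*)/\lambda\ge1-C(a+n^{-1}+\eps_1)>1-\eta_3$.
\end{proof}

\subsection*{3.6. Proof of Proposition 3.2, concluded}
For a direction $\omega\in S^{d-2}$, bisect repeatedly each chord of $\Omega$ parallel to $\omega$. Almost every $\theta\in G$ lies in a maximal full dyadic segment $J(\theta,\omega)$. We show that this segment is usually long.

If it is a proper part of its chord and has length at most $N^{-1/10}$, then its parent $\hat J$ lies in $G'$ by Lemma 3.8. The parent is not full, so $|\hat J\cap(G'\setminus G)|>\eta_2|\hat J|$. The maximal such parents on a chord are disjoint. By Fubini's theorem and (3.4), these $\theta$ form a set of measure at most $\eta_2|G|$. Moreover, for each $\theta$, the directions in which the whole chord has length at most $N^{-1/10}$ form a proportion $\lc N^{-1/10}$.

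Choose $(\theta,\omega,z)$ at random in $G\times S^{d-2}\times Z$, using $\nu_0$ on $Z$. By the preceding paragraph and (3.8), with probability at least $7/8$ we have $|J(\theta,\omega)|>N^{-1/10}$ and $(\theta,z)$ is $5$-good for $J(\theta,\omega)$. Hence there are $\theta_0\in G$ and $Z'\subset Z$, with $\nu(Z')\ge\lambda/2$, such that each $z\in Z'$ has these properties at $\theta_0$ for at least three quarters of the directions.

Let $z,z'\in Z'$ lie in the same cube of $\cR_2$, and put
$$\Delta=|\pi_{\theta_0}z-\pi_{\theta_0}z'|+r_{M-5}(z)+r_{M-5}(z').$$
For at least half of the directions $\omega$, Lemmas 3.6 and 3.1 show that the $2$-jets of the two curves along $\omega$ differ by at most $CN^{1/5}\Delta$ at $\theta_0$. The center of the circular arc $\varphi(u)=\pi_{\theta_0+u\omega}z$ is $((y'-\theta_0)\cdot\omega,y_d)$. It is a Lipschitz function of the $2$-jet, because $\varphi''\le-1/3$. Thus the $y$-components of $z$ and $z'$ differ by $\lc N^{1/5}\Delta$. Since $t$ is the distance from $y$ to $(\theta_0,\pi_{\theta_0}z)$, we conclude that $|z-z'|\lc N^{1/5}\Delta$.

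Apply Lemma 3.7 to each coordinate of $z$, with $S=\bigcup_{z\in Z'}U_z$, $\Lambda\approx N^{1/5}$, $m=N$, consecutive generations starting at $\cR_3$, and $\kappa$ small in terms of $d$. Dilating each of a family of intervals by a factor $K\ge1$ multiplies the measure of their union by at most $K$. So the last term of (3.14) is $\lc\Lambda\sum\rho(P)\le\Lambda\fm(\cT)$.

Let $S_i^*$ be the intersection of the $d+1$ sets $S_i$. On $S_i^*\cap U_P$ we have $|s-s'|\lc|z(s)-z(s')|+r_M(s)+r_M(s')$. By (3.13) and the choice of $\kappa$, this gives $|s-s'|\lc\Lambda(\delta_{i+1}(s)+\delta_{i+1}(s'))$. Hence $|S_i^*\cap U_P|\lc\Lambda\rho(P)$. Summing over $P$ and $i$ and using (3.4), we obtain
$$N|S|\lc\Lambda^2N^{1/3}\lambda+\Lambda\fm(\cT)\lc N^{11/15}\lambda.$$
But $|S|\ge\lambda/4$ by (3.5). For large $N$ this is the desired contradiction. \qed

\section{A counting estimate}

Let $E\subset[1,2]$. A positive sequence $w=(w_j)_{j\ge1}$ and a set $\cS\subset\mathbb N$ are \emph{admissible} if, for some $\eps>0$ and all $j\le j'$,
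\begin{equation}2^{-j}N(E,2^{-j})\lc w_j,\qquad2^{-(1-\eps)(j'-j)}\lc\frac{w_{j'}}{w_j}\lc2^{-\eps\,\#(\cS\cap(j,j'])}.\tag{4.1}\end{equation}
Constants in \S\S4--5 may depend on $d$, $\eps$ and the constants in (4.1). Let $\cD_j$ be the family of dyadic cubes in $\R^d$ of sidelength $2^{-j}$, and write $w(Q)=w_j$ for $Q\in\cD_j$. For a family $\cB$ of cubes, $w(\cB)=\sum_{B\in\cB}w(B)$. For $X\subset\R^d$ let $X^E=\bigcup_{y\in X,\,t\in E}S(y,t)$. Then $|Q^E|\lc w(Q)$.

\state{Proposition 4.1}{Let $E$ be finite and $(w,\cS)$ admissible. For finitely many $j\in\cS$ let numbers $a_Q\ge0$, $Q\in\cD_j$, be given, and put
$$W=\sum_Qa_Qw(Q),\qquad g_j(x,t)=\min\Big\{1,\sum_{Q\in\cD_j:\,Q\cap S(x,t)\ne\emptyset}a_Q\Big\}.$$
With $c_1=c/5$ and $c$ as in Proposition 1.2, we have for $\Lambda\ge1$
$$\Big|\Big\{x:\max_{t\in E}\sum_jg_j(x,t)>\Lambda\Big\}\Big|\lc\Lambda^{-1-c_1}W.$$}

\begin{proof}
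The bound $\lc W/\Lambda$ is immediate, so assume that $\Lambda$ is large. Fix $j_0$ with $2^{-j_0}\sqrt d\le1/200$. We may ignore the scales $j<j_0$. Each sphere meets boundedly many cubes of $\cD_{j_0}$, so we may assume that all cubes lie in $Q_0=[0,2^{-j_0})^d$. Let $t(x)\in E$ attain the maximum, and write $g_j(x)=g_j(x,t(x))$.

\emph{Step 1: pairs of cubes.} Let $Q\in\cD_k$ and $Q'\in\cD_j$ with $j<k$. Suppose that $S(x,t)$ meets both, with $t$ in a given interval of length $2^{-k}$. Then $x$ lies in an annulus of width $O(2^{-k})$ about $Q$, and also in a slab of width $O(2^{-j}/\dist(Q,Q'))$ passing within $1/100$ of its center. Thus the set of $x$ for which $S(x,t(x))$ meets both cubes has measure
\begin{equation}\lc w(Q)\,\frac{2^{-j}}{2^{-j}+\dist(Q,Q')}.\tag{4.2}\end{equation}
For $B\in\cD_i$, $B\subset Q_0$, define
$$v(B)=\sum_{j\in\cS,\,j\ge i}\min\Big\{1,\ 2^{i-j}\sum_{Q'\in\cD_j,\,Q'\subset3B}a_{Q'}\Big\}.$$
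Group the cubes $Q'\in\cD_j$ according to the smallest $B\supset Q$ with $\ell(B)\ge2^{-j}$ and $Q'\subset3B$. From (4.2) and $g_j\le1$ we get
$$\int_{\{x:\,S(x,t(x))\cap Q\ne\emptyset\}}\sum_{j<k}g_j(x)\,dx\lc w(Q)\sum_{B\supset Q}v(B).$$

Let $V=\Lambda^{1-c_1}$ and $X=\{y\in Q_0:\sum_{B\ni y}v(B)>V\}$. If $\sum_jg_j(x)>\Lambda$, then $\sum_{j<k}g_j(x)g_k(x)\ge\Lambda^2/4$. If $x\notin X^E$, every cube $Q$ met by $S(x,t(x))$ has $\sum_{B\supset Q}v(B)\le V$. So the part of our set outside $X^E$ has measure $\lc\Lambda^{-2}VW=\Lambda^{-1-c_1}W$. Since $(1-c_1)(1+c/2)\ge1+c_1$, it remains to prove
\begin{equation}|X^E|\lc V^{-1-c/2}W.\tag{4.3}\end{equation}

\emph{Step 2: construction of a tree.} Let $m=\lfloor V^{1/4}\rfloor$. Split $v=v'+v''$ according as $j<i+m$ or $j\ge i+m$. By the lower bound in (4.1),
$$\sum_Bv'(B)w(B)\lc W,\qquad\sum_Bv''(B)w(B)\lc2^{-\eps m}W.$$
For $u>0$ let $\cB'_u$ be the family of maximal cubes $B$ with $\sum_{B'\supset B}v'(B')>u$, and define $\cB''_u$ in the same way using $v''$. A cube $B$ belongs to $\cB'_u$ for a set of $u$ of measure $v'(B)$. Hence
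$$\int_0^\infty w(\cB'_u)\,du\lc W,\qquad\int_0^\infty w(\cB''_u)\,du\lc2^{-\eps m}W.$$
For some $u\le1$, the family $\cB''_u$ covers $\{y:\sum_{B\ni y}v''(B)>1\}$ and has $w(\cB''_u)\lc2^{-\eps m}W$. This part of $X$ is acceptable in (4.3).

Put $\Delta=2m^2$ and $N=\lfloor(V-1)/\Delta\rfloor\approx V^{1/2}$. Choose $u\in(0,\Delta)$ so that the families $\cB_n=\cB'_{u+(n-1)\Delta}$, $1\le n\le N$, satisfy $\sum_nw(\cB_n)\lc W/\Delta$. The family $\cB_N$ covers the rest of $X$.

Suppose that $\tilde B\in\cB_{n+1}$ is contained in $B\in\cB_n$, with sidelengths $2^{-\tilde\imath}$ and $2^{-i}$. Then
$$\Delta<\sum_{\tilde B\subset B'\subset B}v'(B')\le m\big(\#(\cS\cap(i,\tilde\imath])+m\big).$$
Thus $(i,\tilde\imath]$ contains at least $m$ elements of $\cS$, and (4.1) gives
\begin{equation}w(\tilde B)\lc2^{-\eps m}w(B),\qquad\frac{w(B)}{\ell(B)}\,\ell(\tilde B)\lc2^{-\eps m}w(\tilde B).\tag{4.4}\end{equation}

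Let $\cQ_n$ consist of the cubes $B\times I$, where $B\in\cB_n$ and $I$ is a dyadic interval of length $\ell(B)$ that meets $E$. These families form a tree $\cT$. For each $B$ there are $\lc w(B)/\ell(B)$ intervals $I$. The projections of the children to the $t$-axis, summed over $I$, have measure $\lc\max_{\tilde B}w(\tilde B)$. Their projections to each of the other axes, summed over $I$, have measure $\lc(w(B)/\ell(B))\sum_{\tilde B}\ell(\tilde B)$. By (4.4),
$$\fm(\cT)\lc(N^{-1}+2^{-\eps m})\sum_nw(\cB_n)\lc W/V.$$
Proposition 1.2 now gives (4.3).
\end{proof}

\section{Radii in one dyadic interval}

Set $p_0=1+c_1/3$.

\state{Proposition 5.1}{Let $(w,\cS)$ be admissible for $E\subset[1,2]$, and let $1\le s<p_0$. There is $\gamma>0$ such that, for $\sigma\ge1$ and finite families of compactly supported $L^2$ functions $f_j$ with $j\in\cS$, $j\ge\max\{\sigma,10\}$,
$$\Big\|\sup_{t\in E}\Big|\sum_j\cA_t^jf_j\Big|\Big\|_s^s\lc2^{-\gamma\sigma}\sum_jw_j2^{j(d-(d-1)s)}\big\|[f_j]_{\sigma-j}\big\|_s^s.$$}

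\begin{proof}
We may assume that $E$ is finite and linearize the supremum by a function $t(x)$. Let
$$Th=\sum_jT_jh_j,\qquad T_jh_j(x)=2^{j(d-1)}\cA^j_{t(x)}h_j(x),$$
and give the $j$th copy of $\R^d$ the measure $w_j2^{jd}dy$. By Lemma 2.1(ii), $T$ is bounded on $L^1$.

Let $h$ be the characteristic function of a set of measure $W$. Lemma 2.1(ii) gives $\sum_j\|T_jh_j\|_2^2\lc W$. For $Q\in\cD_j$ put
$$a_Q=2^{jd}\int h_j(y)(1+2^j\dist(y,Q))^{-d-1}dy.$$
Then $\sum a_Qw(Q)\lc W$. By Lemma 2.1(i), $|T_jh_j(x)|$ is dominated by the sum of $a_Q$ over the cubes of $\cD_j$ meeting $S(x,t(x))$. Consequently, for $K\ge1$,
$$|Th(x)|\le K^{-1}\sum_j|T_jh_j(x)|^2+CK\sum_jg_j(x,t(x)).$$
For large $\alpha$ take $K=\alpha^{c_1/3}$. Proposition 4.1 gives
$$|\{|Th|>\alpha\}|\lc\big((K\alpha)^{-1}+(K/\alpha)^{1+c_1}\big)W\lc\alpha^{-p_0}W.$$
For bounded $\alpha$ this follows from the $L^1$ estimate. So $T$ is of restricted weak type $(p_0,p_0)$, and hence is bounded on $L^s$ for $1\le s<p_0$.

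With $f_j=2^{j(d-1)}h_j$, this is the assertion without the factor $2^{-\gamma\sigma}$. For $s=1$, Lemma 2.1(iii) supplies that factor. Interpolate between $s=1$ and an exponent close to $p_0$, in the weighted $\ell^s$ spaces of normalized $L^2$ spaces over the cubes of $\cD_{j-\sigma}$.
\end{proof}

We return to a general set $E\subset(0,\infty)$ and the notation of \S2. Put
$$x_{k,j}=2^{j(d/s-(d-1))}\|\phi_{j-k}\|_s.$$

\state{Corollary 5.2}{Let $1\le s<p_0$, fix $k$, and suppose that $2^{-j}n_{k,j}\lc w_j$.

(i) If $2^{-(1-\eps)}\le w_{j+1}/w_j\le2^{-\eps}$, then $\|\fM_{\sigma,k}g\|_s^s\lc2^{-\gamma\sigma}\sum_jw_jx_{k,j}^s$.

(ii) If $(j/j')^3\le w_{j'}/w_j\le(j/j')^\eps$ for $j\le j'$, then
$$\|\fM_{\sigma,k}g\|_s^s\lc2^{-\gamma\sigma}\sum_{i\ge0}w_{2^i}\Big(\sum_{2^i\le j<2^{i+1}}x_{k,j}\Big)^s.$$}

\begin{proof}
Rescale to $k=0$. For (i) take $\cS=\mathbb N$. In (ii), every set $\cS$ with at most one element in each block $[2^i,2^{i+1})$ is admissible, uniformly. Choose that element at random, with probability proportional to $x_{0,j}$, and divide the corresponding function by its probability. The expectation of the resulting sum is the original sum. For every choice, Proposition 5.1 gives the bound in (ii). Now apply Minkowski's inequality.
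\end{proof}

\section{$L^p$ estimates}

Necessity in Theorems I--III is contained in \cite{SWW2}. For sufficiency we verify (2.1). In this section we use $\|\fM_\sigma g\|_p^p\le\sum_k\|\fM_{\sigma,k}g\|_p^p$.

\begin{proof}[Proof of Theorem I]
Let $\eps=\frac12\min\{\beta,1-\beta\}$ and
$$\alpha_{k,j}=\sum_{i\ge0}2^{-\eps|i-j|}2^{-i\beta}n_{k,i}.$$
Condition (1.1) implies (1.2), and also $\sup_l\sum_j\alpha_{j-l,j}<\infty$. Corollary 5.2(i) applies with $s=p$ and $w_j=2^{-j(1-\beta)}\alpha_{k,j}$. Since $d-(d-1)p=1-\beta$, it gives
$$\sum_k\|\fM_{\sigma,k}g\|_p^p\lc2^{-\gamma\sigma}\sum_{k,j}\alpha_{k,j}\|\phi_{j-k}\|_p^p\lc2^{-\gamma\sigma}\sum_l\|\phi_l\|_p^p.\qedhere$$
\end{proof}

\begin{proof}[Proof of the $L^{p_d}$ bound in Theorem III]
Let $p=p_d$, $\eps=(p-1)/2$, $u_{k,j}=2^{-j}n_{k,j}$ and $c_{k,i}=2^{ip}u_{k,2^i}$. Since $u_{k,j'}\lc u_{k,j}$ for $j\le j'$, condition (1.3) implies
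\begin{equation}\sum_{k\in I}\sum_{2^i\le|I|}c_{k,i}\lc|I|.\tag{6.1}\end{equation}
Put $w_{k,j}=\sum_{i\ge0}u_{k,2^i}\min\{(2^i/j)^\eps,(2^i/j)^3\}$. Then
$$\tilde c_{k,i}:=2^{ip}w_{k,2^i}=\sum_{m=-i}^02^{(3-p)m}c_{k,i+m}+\sum_{m>0}2^{-(p-\eps)m}c_{k,i+m}.$$
The shifted array $c_{k,i+m}$ satisfies (6.1) with an additional factor $\max\{1,2^m\}$. As $p-\eps>1$, the array $\tilde c$ satisfies (6.1) too. For each $k$ the sequence $w_{k,j}$ meets the hypotheses of Corollary 5.2(ii). Therefore
$$\sum_k\|\fM_{\sigma,k}g\|_p^p\lc2^{-\gamma\sigma}\sum_{k,i}\tilde c_{k,i}\Big(2^{-i}\sum_{1\le j<2^{i+1}}\|\phi_{j-k}\|_p\Big)^p.$$
By the Carleson embedding theorem on $\mathbb Z$ (as in \cite[Lemma 6.3]{STW}), the last sum is $\lc\sum_l\|\phi_l\|_p^p$.
\end{proof}

\section{Weak type $(p,p)$ estimates}

\subsection*{7.1. Proof of Theorem II and of the weak type bound in Theorem III}
Put $\kappa_j=2^{j(d-1)}$ if $p<p_d$, and $\kappa_j=2^{j(d-1)}/j$ if $p=p_d$. For $1\le s<p_0$ we have, uniformly in $k$,
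\begin{equation}\|\fM_{\sigma,k}g\|_s^s\lc2^{-\gamma\sigma}\sum_j\kappa_j^{p-s}\|\phi_{j-k}\|_s^s.\tag{7.1}\end{equation}
For $p<p_d$ this is Corollary 5.2(i) with $w_j=2^{-j(1-\beta)}$. For $p=p_d$ it follows from Corollary 5.2(ii) with $w_j=j^{1-p}$ and H\"older's inequality in each block.

Fix $s\in(p,p_0)$ and $\alpha>0$. For each $k$, split $g_{j-k}$ according as $\phi_{j-k}>\alpha\kappa_j$ or not. The cutoffs are constant on the cubes used to define $\phi_{j-k}$. Apply (7.1) with exponent $1$ to the first part and with exponent $s$ to the second. Summing in $k$, we obtain
\begin{align*}
|\{\fM_\sigma g>2\alpha\}|&\lc2^{-\gamma\sigma}\sum_l\int\Big(\frac{\phi_l}\alpha\sum_{j:\,\alpha\kappa_j<\phi_l}\kappa_j^{p-1}+\frac{\phi_l^s}{\alpha^s}\sum_{j:\,\alpha\kappa_j\ge\phi_l}\kappa_j^{p-s}\Big)dx\\
&\lc2^{-\gamma\sigma}\alpha^{-p}\sum_l\|\phi_l\|_p^p,
\end{align*}
because $\kappa_j$ grows geometrically. This is (2.1) with $q=\infty$. \qed

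\medskip
Theorem 1.1(i) follows from Theorems I and II, with $c_0=p_0-1$.

\subsection*{7.2. Regular sets in low dimensions}
Let $d\ge3$ and $p=p_d$. The same splitting shows that (1.4) suffices for weak type $(p,p)$ under hypothesis $(\widetilde{\mathcal R}_{p_d})$ of \cite{STW}. This remark uses the notation of that paper and is not needed elsewhere.

By \cite[(4.6), Propositions 4.2 and 5.1]{STW}, only the operator $M_\sigma$ of \cite[(4.5)]{STW} has to be estimated. Fix $k$ and $1\le s<2$. By \cite[Lemma 2.3(ii)]{STW}, the $s$th power of the $L^s$ norm of its $k$th part is
$$\lc2^{-\gamma\sigma}\sum_\mu v_\mu\Big(\sum_{j\le\mu}x_{k,j}\Big)^s,\qquad v_\mu=2^{-\mu}\sum_{J\in\mathcal J^k_\mu}\#J.$$
The regularity hypothesis and (1.4) give $\sum_{\mu\ge n}v_\mu\lc n^{1-p}$. By the weighted Hardy inequality, the sum over $\mu$ is $\lc\sum_jj^{s-p}x_{k,j}^s$. So this part satisfies (7.1), and \S7.1 applies with $s\in(p,2)$. For $d\ge3$ this settles the borderline case left open in \cite[Theorem 1.1(ii)]{STW}.

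\section{Counterexamples in two dimensions}

We prove Theorem IV. For $\cP\subset\mathbb N$ let $n(j)=\#(\cP\cap[1,j])$, and put
$$E=\Big\{1+\sum_{j\notin\cP}b_j2^{-j}:b_j\in\{0,1\}\Big\},\qquad X_j=\Big\{\sum_{i\in\cP,\,i\le j}b_i2^{-i}:b_i\in\{0,1\}\Big\}.$$
Then $N(E,2^{-j})\le2^{j-n(j)}$ and $\#X_j=2^{n(j)}$. For $p<2$ choose $\cP$ with $n(j)=\lfloor(2-p)j\rfloor$, and put $h_j=1$. For $p=2$ choose $\cP=\{2,4,8,\dots\}$, and put $h_j=1/j$. The conditions on $E$ in Theorem IV hold, and in both cases
\begin{equation}h_j^p\,2^{n(j)-(2-p)j}\approx h_j,\qquad\sum_{j\le m}h_j\approx n(m)\quad(m\text{ large}).\tag{8.1}\end{equation}
For $p=3/2$, $E$ is the set in Theorem 1.1(ii).

Let $K$ be large, and choose $m$ with $n(m)=\lfloor K^2/10\rfloor$. Define
$$P_j=\{y:\dist(y_1,X_j)\le5\cdot2^{-j},\ |y_2|\le K2^{-j}\},\qquad f=\sum_{2\log_2K\le j\le m}h_j2^jK^{-1}\chi_{P_j}.$$
The coefficients grow geometrically, so (8.1) gives
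\begin{equation}\|f\|_p^p\lc\sum_j(h_j2^j/K)^p|P_j|\lc K^{1-p}\sum_{j\le m}h_j\lc K^{3-p}.\tag{8.2}\end{equation}

For $0\le k<2^m$, separate binary digits to write $1+k2^{-m}=u_k+t_k$ with $u_k\in X_m$ and $t_k\in E$. As $k$ runs through this range, the $j$th digit changes fewer than $2^j$ times. Thus $\sum_k|u_{k+1}-u_k|\le n(m)$, and hence $\sum_k|t_{k+1}-t_k|\le n(m)+1$.

Fix $|v|\le1/K$. Let $\Phi(t)=\sqrt{t^2-v^2}$ and $\xi_k=u_k+\Phi(t_k)$. Since $|\Phi'-1|\le K^{-2}$ on $[1,2]$,
$$\sum_k|\xi_{k+1}-\xi_k-2^{-m}|\le(n(m)+1)K^{-2}\le1/8.$$
The intervals $[\xi_k,\xi_k+2^{-m}]$ therefore cover a set of measure at least $3/4$.

Let $x=(x_1,v)$ with $x_1\in[\xi_k,\xi_k+2^{-m}]$. The circle $S(x,t_k)$ passes through a point $(u,0)$ with $u_k\le u\le u_k+2^{-m}$, so $\dist(u,X_j)\le2^{-j}$ for all $j\le m$. If $2^j\ge K^2$, then on the arc through that point with $|y_2|\le K2^{-j}$ we have $|dy_1/dy_2|\le4/K$. This arc lies in $P_j$. Consequently
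$$\cM_Ef(x)\ge\cA_{t_k}f(x)\gtrsim\sum_{2\log_2K\le j\le m}h_j\gtrsim K^2.$$
As $v$ varies, these points $x$ form a set of measure at least $1/K$. With (8.2) we conclude that
$$\frac{\|\cM_Ef\|_{L^{p,\infty}}^p}{\|f\|_p^p}\gtrsim\frac{K^{2p-1}}{K^{3-p}}=K^{3p-4},$$
which is unbounded for $p>4/3$. This proves Theorem IV and Theorem 1.1(ii). \qed

\end{document}
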